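# Uniqueness in law for quasilinear SPDEs with space-time white noise and Hölder coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove uniqueness in law for the system $\partial_tu=\partial_x^2A(u)+b(u)+\sigma(u)\xi$ driven by space-time white noise, when $DA$ is parabolic, $\sigma$ is invertible, and both are Hölder continuous with an arbitrary positive exponent. No monotonicity is assumed. The proof freezes the coefficients and uses the divergence structure to sum the resulting critical perturbation over all scales. Through the chain rule of Bruned, Gerencsér and Nadeem, the law of the quasi-generalised KPZ equation then extends continuously to Hölder coefficients, with a distribution in front of $(\partial_xu)^2$.

## 1 Introduction

The subject of this article is the quasilinear system
$$\partial_tu=\partial_x^2A(u)+b(u)+\sigma(u)\xi,\qquad u(0)=u_0,\tag{1.1}$$
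on $[0,T]\times\mathbb T$, where $\mathbb T=\mathbb R/\mathbb Z$. The unknown takes values in an open set $\mathcal O\subset\mathbb R^d$, and $\xi$ is an $\mathbb R^d$-valued space-time white noise. We write $a=DA$.

For stochastic differential equations, non-degenerate noise makes the law unique far below Lipschitz regularity [SV79]. We ask whether the same holds for (1.1). Three groups of results bear on this question.

- **Monotonicity.** For $d=1$, $a$ bounded above and below, and $\sigma$ Lipschitz, the variational method [KR81] gives well-posedness, see [BGN24, Sec. 4.2]. Martingale solutions for porous medium operators are constructed in [DGG21].
- **Pathwise theories.** The works [OW19a, FG19, BDH19, GH19] treat quasilinear singular equations. Bruned, Gerencsér and Nadeem [BGN24] identify the renormalised quasi-generalised KPZ equation for space-time white noise. Their coefficients have five or six derivatives.
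- **Semilinear equations.** For the stochastic heat equation, pathwise uniqueness holds for Hölder exponents above $3/4$ [MP11] and at $3/4$ [LXY26]. Below $3/4$, uniqueness in law can fail if $\sigma$ vanishes [MMP14]. The non-degenerate case was studied in [BP12] for nonlocal coefficients. For pointwise coefficients, Han proved uniqueness in law above $2/3$ [Han26a] and then for every positive exponent [Han26b].

To our knowledge, no uniqueness theorem covers a nonlinear $A$ together with a general Hölder $\sigma$, for any exponent below one. We treat all exponents, and systems as well.

**Definition 1.1.** A *solution* of (1.1) consists of a filtered probability space with a white noise $\xi$, a stopping time $\zeta\in(0,T]\cup\{\infty\}$, and a continuous adapted $\mathcal O$-valued field $u$ defined for $t\le T$, $t<\zeta$. We require that (1.1) holds in the Itô sense against smooth test functions. On $\{\zeta\le T\}$ we require that $\{u(t):t<\zeta\}$ is not relatively compact in $C(\mathbb T,\mathcal O)$.

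**Theorem 1.2.** *Let $\gamma\in(0,1]$. Assume that $a$ and $\sigma$ are locally $\gamma$-Hölder on $\mathcal O$, that the eigenvalues of $a$ have positive real part, and that $\sigma$ is invertible. Let $b$ be measurable and locally bounded, and let $u_0\in C^\alpha(\mathbb T,\mathcal O)$ with $\alpha>\frac12-\frac\gamma8$. Then for every $t\le T$, the law of $u|_{[0,t]}$ on the event $\{\zeta>t\}$ is the same for all solutions of (1.1).*

The proof shows that solutions remain in this class of initial data. One non-monotone example is the two-species cross-diffusion system of [SKT79] with noise $\sqrt{u_i}\,\xi_i$ and $\mathcal O=(0,\infty)^2$.

The second result concerns the quasi-generalised KPZ equation
$$\partial_tu=\partial_x(a(u)\partial_xu)+f(u)(\partial_xu)^2+g(u)\xi,\qquad f=aH'.\tag{1.2}$$

**Theorem 1.3.** *Let $a,g,H:\mathbb R\to\mathbb R$ be bounded and locally $\gamma$-Hölder, with $a\ge\lambda>0$, $H(0)=0$ and $g$ nowhere zero. Let $u_0$ be as above.*

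1. *Equation (1.1) with $A'=a$, $b=0$, $\sigma=g$ has a solution on all of $[0,1]$, and it is unique in law.*
2. *Let $(a_n,g_n,H_n)$ be smooth, uniformly bounded, and constant near $\pm\infty$, with $a_n\ge\lambda$ and $H_n(0)=0$. Assume that they converge locally uniformly to $(a,g,H)$. Then the renormalised solutions $u_n$ of (1.2) from [BGN24, Sec. 4] converge in law in $C([0,1]\times\mathbb T)$. The limit depends only on $(a,g,H,u_0)$.*

Here, as in [BGN24], a quasilinear equation is expanded around a linear one with frozen coefficient, and in divergence form the second-order operator produces no counterterm. We take from [BGN24] the chain rule, which carries results from this form to (1.2).

With Hölder coefficients, we expand the law of the solution rather than its paths. The freezing error $\partial_x^2(A(u)-cu)$ creates two difficulties that are absent for linear $A$.

1. It has the order of the noise at every scale, so Girsanov's theorem cannot remove it. Its contributions have to be summed in $L^1$ over positions and scales, while Gaussian smoothing gives only $L^2$ control.
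2. After normalisation at a given scale, it is still an unbounded function of the solution.

We resolve them as follows.

1. The two derivatives in front of $A(u)$ give two vanishing moments. These yield a weighted lower bound on the Gaussian covariance (Lemma 3.2), which converts $L^2$ control into $L^1$ control.
2. We allow test functionals with exponential growth and prove a matching moment bound for every solution (Lemma 2.4).

Several ingredients are classical. Perturbation and localisation go back to [SV79], and the use of a supremum of the difference of two laws follows [BP09]. The splitting of $A(u)$ is a form of Bony's paralinearisation [Bon81]. The convex comparison in Lemma 2.4 is in the spirit of [Haj85]. We claim no novelty for linear $A$, where the closest work is [Han26b].

The paper is arranged as follows. Section 2 introduces the frozen operator, a decomposition into scales, and a model equation with small nonlinearities. Section 3 proves uniqueness for the model equation and deduces Theorem 1.2. Section 4 proves Theorem 1.3.

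## 2 Expansion around a frozen equation

### 2.1 The frozen operator

After a rescaling we will work on $Z=[0,T]\times\mathbb R/L\mathbb Z$ with $L\ge100$. For $z=(t,x)$ and $w=(s,y)$, set
$$|z-w|=|t-s|^{1/2}+\operatorname{dist}(x,y).$$
A ball of radius $\rho$ has volume at most $C\rho^3$. We write $\|\cdot\|_\alpha$ and $[\cdot]_\alpha$ for the Hölder norm and seminorm in this distance.

Fix a compact set $\mathfrak C$ of matrices whose eigenvalues have positive real part. A smooth map $c:Z\to\mathfrak C$ is *slow* if its derivatives of orders $1$ to $20$ are bounded by $1$. For slow $c$, let
$$\mathcal Lf=\partial_tf-\partial_x^2(cf)+Mf.$$
Let $p(z,w)$ be its fundamental solution, set to zero for $t\le s$. Let $P_{t,s}$ be the evolution operators, and let $\mathcal Gf=\int p(\cdot,w)f(w)\,dw$.

Constants denoted by $C$ or hidden in $\lesssim$ depend only on $d$, $\mathfrak C$, and the numbers $\lambda,\gamma'$ of Assumption 2.3 below. They do not depend on $L$, $T$ or $c$.

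**Proposition 2.1.** *If $M$ is large enough in terms of $d$ and $\mathfrak C$, the following hold.*

(i) *For $k+l\le5$,*
$$|\partial_x^k\partial_y^lp(z,w)|\lesssim|z-w|^{-1-k-l}(1+|z-w|)^{-4}.$$
*The $P_{t,s}$ are uniformly bounded on $C^k$ for $k\le3$.*

(ii) *For $\alpha\in[\frac14,\frac12]$,*
$$\|\mathcal G\partial_x^2f\|_\alpha\lesssim\sup_t\|f(t)\|_{C^\alpha},\qquad\|\mathcal Gf\|_\alpha\lesssim\|f\|_\infty,$$
$$\|P_{\cdot,0}f\|_\alpha+\sup_tt^{(1-\alpha)/2}\|\partial_xP_{t,0}f\|_\infty\lesssim\|f\|_{C^\alpha}.$$

(iii) *One has*
$$\|\mathcal G\partial_x^2f\|_{L^2}+\|\mathcal Gf\|_{L^2H^2}\lesssim\|f\|_{L^2},\qquad\|\mathcal Gf(s)\|_{H^2}^2\lesssim\int_0^s\|f\|_{H^1}^2.$$
*If $\mathcal L^*f=0$ on $[0,s]$, then $\int_0^s\|f\|_{H^1}^2\lesssim\|f(s)\|_{L^2}^2$.*

On time intervals of unit length, (i) and (ii) are the classical Gaussian and Schauder estimates for parabolic systems [Eid69], [Fri64, Ch. 9], periodised in space. Item (iii) consists of energy estimates for $\mathcal L$ and $\mathcal L^*$, and of duality. For $\mathcal L$ one uses the matrix weight $S=\int_0^\infty e^{-\tau c^\top}e^{-\tau c}d\tau$, which satisfies $Sc+c^\top S=I$. Iterating in time loses a factor $e^{Ct}$, which the mass absorbs. We fix such an $M$.

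By (i), $\|p(z,\cdot)-p(z',\cdot)\|_{L^2}^2\lesssim|z-z'|$. Hence a stochastic convolution with bounded predictable integrand has all moments of $\|\cdot\|_\alpha$ finite, for $\alpha<\frac12$. These moments are controlled by $L$, $T$ and the bound on the integrand.

### 2.2 Scales and main kernels

A *cell* is a triple $Q=(s,y,r)\in Z\times(0,1]$. We write $w=(s,y)$ and $w_i=(s,y+ir)$, and we use primes for a second cell $Q'$. Set
$$d\nu=r^{-4}dy\,dr,\qquad d\mu=ds\,d\nu,\qquad Y_Qf=r^{-1/2}\sum_{i=0}^3(-1)^{3-i}\binom3if(w_i).$$

Choose an even $\varphi\in C_c^\infty(-1,1)$ with $\hat\varphi\ge0$ and $\int_0^\infty k^{-3}|e^{ik}-1|^6\hat\varphi(k)\,dk=1$. Define $\psi$ by $\hat\psi(k)=-(e^{-ik}-1)^3\hat\varphi(k)$. Then $\psi=\tilde\psi''$ for a smooth $\tilde\psi$ supported in $[-4,4]$. Put
$$\psi_Q(x)=r^{1/2}\psi\Big(\frac{x-y}r\Big),\qquad f[Q]=\int f(s,x)\psi_Q(x)\,dx,\qquad\phi_Q(z)=p(z,\cdot)[Q].$$

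Fourier series give, at each fixed time $s$,
$$\partial_x^2f=\int\psi_Q\,Y_Qf\,d\nu+\mathcal Sf,\tag{2.1}$$
$$\int|f[Q]|^2d\nu\lesssim\|f(s)\|_{L^2}^2,\qquad\int|Y_Qf|^2d\nu\lesssim\|f(s)\|_{H^2}^2.\tag{2.2}$$
Here $\mathcal S$ has the rapidly decreasing multiplier $-k^2\int_{|k|}^\infty r^{-3}|e^{ir}-1|^6\hat\varphi(r)\,dr$, so it is smoothing. Identity (2.1) holds in the sense of distributions for Hölder $f$.

Finally, let $D(z,Q)=r+|z-w|$ and
$$\mathcal K(Q',Q)=\sum_{i=0}^3\frac{r^{7/2}}{r'^{1/2}D_i^3}\min\Big(1,\frac{r'}{D_i}\Big)^3,\qquad D_i=D(w_i',Q).$$
We regard $\mathcal K$ as an integral operator with respect to $\mu(dQ)$.

**Lemma 2.2.**

(a) *For $k\le3$, one has $|\partial_x^k\phi_Q|\lesssim r^{7/2}D^{-3-k}(1+D)^{-2}$, where $D=D(\cdot,Q)$.*

(b) *If $|\partial_x^kf|\le r^{7/2}D^{-3-k}$ for $k=0,3$, then $|Y_{Q'}f|\lesssim\mathcal K(Q',Q)$.*

(c) *One has $\mathcal K\omega\lesssim\omega$ for $\omega=r^\beta$ with $\beta\in[-\frac14,1]$, and for $\omega=\omega_\kappa:=r^\kappa(r^2+s)^{-\kappa}$ with $\kappa\in[0,\frac14]$. The adjoint $\mathcal K^*$ is bounded on $L^1(\mu)$ and on $L^2(\mu)$.*

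(d) *For $\alpha\in[\frac14,\frac12]$, one has $\|\int\phi_QB_Q\,d\mu\|_\alpha\lesssim\sup_Qr^{1/2-\alpha}|B_Q|$.*

(e) *The functions $p(z,\cdot)$ and $p_Q:w'\mapsto Y_Q\,p(\cdot,w')$ are uniformly bounded in $L^2(Z)$.*

*Proof.* (a) If $|z-w|\ge10r$, integrate by parts twice using $\psi=\tilde\psi''$ and apply the kernel bound. Otherwise use the bound for $P_{t,s}$ on $C^k$ and $\|\psi_Q\|_{C^k}\lesssim r^{1/2-k}$.

(b) If $\min_iD_i\le10r'$, bound the four values of $f$ separately. Otherwise $D$ is comparable to $D_0$ between $w_0'$ and $w_3'$, and we use the third derivative.

(c) For $z\in Z$ and $\rho>0$, direct integration gives
$$\int_{D(z,Q)\le\rho}r^{7/2+\beta}d\mu\lesssim\rho^{7/2+\beta},\qquad\int_{D(z,Q)\le\rho}r^{7/2}\omega_\kappa\,d\mu\lesssim\rho^{7/2+\kappa}(\rho^2+t)^{-\kappa}.\tag{2.3}$$
The region $D_i\sim\rho$ therefore contributes to $\mathcal Kr^\beta(Q')$ at most
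$$C\,r'^\beta(\rho/r')^{1/2+\beta}\min(1,r'/\rho)^3,$$
which is summable over dyadic $\rho$. The same computation applies to $\omega_\kappa$, because
$$\rho^\kappa(\rho^2+s')^{-\kappa}\le\omega_\kappa(Q')\max(\rho/r',r'/\rho)^\kappa.$$

For fixed $r'$, the map $w'\mapsto w_i'$ preserves measure. Also $\int_0^\infty r'^{-7/2}\min(1,r'/\rho)^3dr'\lesssim\rho^{-5/2}$. Summing over dyadic $\rho\ge r$, we get
$$\int\mathcal K(Q',Q)\,r'\,\mu(dQ')\lesssim\sum_\rho r^{7/2}\rho^{-5/2}\lesssim r.$$
Schur's test with the function $r$ gives the $L^2$ bound. The case $\beta=0$ gives the $L^1$ bound.

(d) Assume that the supremum is $1$. Then $\int\psi_QB_Q\,d\nu=\partial_x^2\int_0^1f_r\,dr/r$, with $|f_r|\lesssim r^\alpha$ and $|\partial_xf_r|\lesssim r^{\alpha-1}$. The last integral is bounded in $C^\alpha$, and Proposition 2.1(ii) applies.

(e) The bound for $p$ follows from Proposition 2.1(i). Arguing as in (b),
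$$|p_Q(w')|\lesssim r^{-1/2}\sum_i|w_i-w'|^{-1}\min(1,r/|w_i-w'|)^3.$$
The square of this function has bounded integral. ∎

The first integral in (2.3) converges at $r=0$ because of the two vanishing moments of $\psi$. This is where the divergence form is used.

### 2.3 The model equation

We consider
$$v(z)=\int p(z,w)\,\varsigma(w,v(w))\,\xi(dw)+\int\phi_Q(z)B_Q(v)\,d\mu,\tag{2.4}$$
$$B_Q(v)=\mathfrak g(w,v(w))\,Y_Qv+\mathfrak h_Q\big(v(w_0),\dots,v(w_3)\big).$$
A solution is an adapted field with $\|v\|_{1/4}<\infty$ almost surely.

**Assumption 2.3.** The coefficients are jointly measurable. One has $\varsigma\varsigma^\top(w,\cdot)=e(w)+\mathfrak k(w,\cdot)$ with $\lambda I\le e\le\lambda^{-1}I$. For some $\gamma'\in(0,1)$ and $\varepsilon\le\lambda/2$, the functions $\mathfrak k(w,\cdot)$, $\mathfrak g(w,\cdot)$ and $\mathfrak h_Q$ have $C^{\gamma'}$ norm at most $\varepsilon$.

Let $v$ be a solution. For a deterministic matrix-valued $V\in L^2(Z)$ with $d$ columns and $V[\cdot]\in L^1(\mu)$, define the continuous semimartingale
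$$X_t(V)=\int_{s\le t}V(w)\,\varsigma(w,v(w))\,\xi(dw)+\int_{s\le t}V[Q]\,B_Q(v)\,d\mu.$$

**Lemma 2.4.** *If $\varepsilon$ is small enough, every moment of $Y_Qv$ is bounded uniformly in $Q$. Moreover, for row vectors $F$,*
$$\log\mathbb E\,e^{X_t(F)}\le C_*\|F\mathbf 1_{s\le t}\|_{L^2}^2+C_*\|F[\cdot]\|_{L^1(\mu)}.\tag{2.5}$$

*Proof.* Let $N_Q=\int p_Q\,\varsigma\,\xi$. Lemma 2.2(a,b) gives
$$|Yv|+1\le|N|+1+C\varepsilon\,\mathcal K(|Yv|+1).$$
Since $|Y_Qv|\le4\|v\|_{1/4}\,r^{-1/4}$, Lemma 2.2(c) allows us to iterate. This yields
$$|Yv|+1\le\mathcal J(|N|+1),\qquad\mathcal J=\sum_{n\ge0}(C\varepsilon\mathcal K)^n.$$
As $\mathcal J1\le2$, the first claim follows from Lemma 2.2(e) and the Burkholder inequality.

For (2.5), we may assume that $F$ vanishes after time $t$. Put $\mathfrak a=\mathcal J^*|F[\cdot]|$. By Lemma 2.2(c) and (2.2),
$$\|\mathfrak a\|_{L^1(\mu)}\lesssim\|F[\cdot]\|_{L^1(\mu)},\qquad\|\mathfrak a\|_{L^2(\mu)}\lesssim\|F\|_{L^2}.$$
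We have $X_t(F)\le\Phi(\varsigma\xi)+\|\mathfrak a\|_{L^1(\mu)}$, where $\Phi$ is the convex functional
$$\Phi(\Xi)=\Xi(F)+\int\mathfrak a(Q)\,|\Xi(p_Q)|\,d\mu.$$

Let $\Lambda^2=2/\lambda$, and let $\xi'$ be a white noise independent of the whole filtration. By Lévy's theorem,
$$\hat\xi=\Lambda^{-1}\big(\varsigma\xi+(\Lambda^2I-\varsigma\varsigma^\top)^{1/2}\xi'\big)$$
is a white noise. The conditional expectation of $\Lambda\hat\xi$ given the original $\sigma$-algebra is $\varsigma\xi$. Jensen's inequality gives $\mathbb Ee^{\Phi(\varsigma\xi)}\le\mathbb Ee^{\Phi(\Lambda\hat\xi)}$.

By Lemma 2.2(e), $\mathbb E\Phi(\hat\xi)\lesssim\|\mathfrak a\|_{L^1(\mu)}$. A shift by $f\in L^2$ changes $\Phi$ by at most
$$\|F\|_{L^2}\|f\|_{L^2}+\|\mathfrak a\|_{L^2(\mu)}\|Y\mathcal Gf\|_{L^2(\mu)}\lesssim\|F\|_{L^2}\|f\|_{L^2},$$
by (2.2) and Proposition 2.1(iii). Gaussian concentration gives (2.5). ∎

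## 3 Uniqueness in law

### 3.1 Main result for the model equation

**Theorem 3.1.** *There is $\varepsilon_0>0$, depending only on $d,\mathfrak C,\lambda,\gamma'$, with the following property. If Assumption 2.3 holds with $\varepsilon\le\varepsilon_0$, then all solutions of (2.4) have the same law.*

We test two solutions against a family of functionals that is stable under Itô's formula. These functionals depend on finitely many *marks* $j=1,\dots,J$, of two kinds.

- A *point mark* is a pair $(z_j,\ell_j)\in Z\times(0,1]$. It carries the functional $\mathfrak l_jf=f(z_j)$.
- A *difference mark* is a cell $Q_j$. It carries $\mathfrak l_jf=Y_{Q_j}f$, and we set $\ell_j=1$.

Let $t_j$ be the time of the mark, and let $V_j(w)=\mathfrak l_j\,p(\cdot,w)$. Then $V_j$ vanishes for $s\ge t_j$, and $V_j[Q]=\mathfrak l_j\phi_Q$ is in $L^1(\mu)$. Also $X_t(V_j)=\mathfrak l_jv$ for $t\ge t_j$.

Stack the $V_j$ into a $dJ\times d$ matrix $V$, and put
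$$\Sigma_t=\operatorname{diag}(\ell_jI_d)+\int_{s>t}VeV^\top dw.$$

### 3.2 A lower bound on the covariance

To each mark we attach a density $m_j$ on cells. It vanishes for $s\ge t_j$. For $s<t_j$ it equals $\mathcal K(Q_j,Q)$ for a difference mark, and
$$m_j(Q)=\min\Big(1,\frac D{\ell_j}\Big)^{1/2}\Big(\frac rD\Big)^{7/2}\frac1{1+D},\qquad D=D(z_j,Q),$$
for a point mark. Let $m_j'=m_j$ in the first case and $m_j'=m_j\mathbf 1_{D\le2\ell_j}$ in the second. Lemma 2.2(c) and (2.3) give
$$\int m_j\,d\mu\lesssim1+\log(1/\ell_j),\qquad\int m_j'\,d\mu\lesssim1.\tag{3.1}$$

Set $m=\sum_jm_j$. If $m(Q)=0$ then $V[Q]=0$, and we use the convention $0/0=0$.

**Lemma 3.2.** *There is $c_0\in(0,1]$, independent of the marks and of $t$, such that*
$$\tilde\Sigma_t:=c_0\Big(\operatorname{diag}(\ell_jI_d)+\int_{s>t}VV^\top dw+\int_{s>t}\Big(1+\frac1m\Big)V[Q]V[Q]^\top d\mu\Big)\le\Sigma_t.$$

*Proof.* Fix $\mathsf x\in\mathbb R^{dJ}$ and let $f=\mathsf x^\top V\mathbf 1_{s>t}$. By (2.2) and $e\ge\lambda I$, it suffices to show
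$$\int_{s>t}\frac{|f[Q]|^2}{m(Q)}\,d\mu\lesssim\|f\|_{L^2}^2+\sum_j\ell_j|\mathsf x_j|^2.\tag{3.2}$$
Define the local scale
$$\varrho(w)=\min\{|z_j-w|+\ell_j:\ j\text{ a point mark with }t_j>s\}.$$
If $r>\varrho/16$, the minimising mark gives $m\gtrsim1$. This part of the integral is then bounded by (2.2).

Suppose now that $r\le\varrho/16$. The minimising mark has $D\le2\varrho$ and $\ell_j\le\varrho$, so
$$m(Q)\gtrsim(r/\varrho)^{7/2}(1+\varrho)^{-1}.\tag{3.3}$$
Take a smooth cutoff $\chi$ that equals $1$ on $B(w,\varrho/4)$, is supported in $B(w,\varrho/2)$, and satisfies $|\partial_t^l\partial_x^k\chi|\lesssim\varrho^{-2l-k}$. If $\varrho=\infty$, take $\chi=1$. In that case the first term in (3.4) below is absent.

The function $(1-\chi)\phi_Q$ starts from zero at time $s$. It therefore equals $\mathcal Gh$, where $h=-[\mathcal L,\chi]\phi_Q$ after time $s$ and $h=0$ before. Applying $\sum_j\mathsf x_j^\top\mathfrak l_j$ gives
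$$f[Q]=\int fh\,dw'+\sum_j\mathsf x_j^\top\,\mathfrak l_j(\chi\phi_Q).\tag{3.4}$$

By Lemma 2.2(a), $|h|\lesssim r^{7/2}\varrho^{-5}(1+\varrho)^{-1}$. The first term in (3.4) is thus at most
$$Cr^{7/2}\varrho^{-2}(1+\varrho)^{-1}\mathcal Mf(w),$$
where $\mathcal M$ is the parabolic Hardy–Littlewood maximal operator. By (3.3), its contribution to (3.2) is at most
$$C\int(\mathcal Mf)^2\int_0^\varrho(r\varrho)^{-1/2}dr\,dw\lesssim\|f\|_{L^2}^2.$$

For the second term, we claim that $|\mathfrak l_j(\chi\phi_Q)|\lesssim\ell_j^{1/2}m_j'(Q)$. For a difference mark this follows from Lemma 2.2(a,b), since $D\sim\varrho$ wherever $\chi$ is not locally constant. A point mark contributes only if $t_j>s$ and $|z_j-w|\le\varrho/2$. Since $\varrho\le|z_j-w|+\ell_j$, this forces $|z_j-w|\le\ell_j$ and $\varrho\le2\ell_j$. Hence $D(z_j,Q)\le2\ell_j$, and the claim follows from Lemma 2.2(a).

By Cauchy–Schwarz, the square of the second term is at most $C\,m\sum_j\ell_j|\mathsf x_j|^2m_j'$. We divide by $m$ and use (3.1). ∎

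### 3.3 Observables and their cost

A *datum* $\mathfrak p$ consists of a time $t\in[0,T]$, a list of marks, and vectors $\beta,\eta\in\mathbb R^{dJ}$. For point marks we require $\eta_j=0$. For difference marks we require $|\eta_j|\le1$ and $t_j\ge t$.

Let $q_\Sigma$ be the centred Gaussian density with covariance $\Sigma$, extended to complex arguments. For a measurable complex function $G$ with $|G|\le1$, set
$$f_t(\mathsf x)=\int e^{\eta\cdot\mathsf y}G(\mathsf y)\,q_{\Sigma_t}(\mathsf x+i\beta-\mathsf y)\,d\mathsf y.$$
This function is entire. We call $f_t(X_t(V))$ an *observable* with datum $\mathfrak p$.

Write $F=\eta^\top V$. It involves only difference marks. Consequently $\mathcal L^*F^\top=0$ before time $t$, and
$$|F[Q]|\lesssim m(Q),\qquad\|F[\cdot]\|_{L^1(\mu)}\lesssim J.\tag{3.5}$$

For $\theta\in(0,\frac12]$, to be fixed in Lemma 3.3, define the weight $W(\mathfrak p)$ by
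$$\begin{aligned}\log W(\mathfrak p)={}&\tfrac12\beta\cdot\tilde\Sigma_t^{-1}\beta-\theta\log\det\tilde\Sigma_t+\theta\int_{s<t}m\,d\mu\\&+\tfrac12\eta\cdot\Sigma_t\eta+C_1\int_{s<t}|F|^2dw+C_2J,\end{aligned}$$
where $C_1=C_*+1+\lambda^{-1}$.

For real $\mathsf x$, Lemma 3.2 gives
$$|f_t(\mathsf x)|\le\exp\big(\eta\cdot\mathsf x+\tfrac12\eta\cdot\Sigma_t\eta+\tfrac12\beta\cdot\tilde\Sigma_t^{-1}\beta\big).$$
Hadamard's inequality and Lemma 2.2(e) give $\det\tilde\Sigma_t\le\det\Sigma_t\le C^J$. By (2.5) and (3.5), we can therefore fix $C_2$, independently of $\theta$, so that
$$\mathbb E|f_t(X_t(V))|\le W(\mathfrak p)\tag{3.6}$$
for every solution and every observable.

A functional has *cost* at most $K$ if it equals $\int\Phi_\iota\,\pi(d\iota)$, where $\pi$ is a complex measure, the $\Phi_\iota$ are observables with data $\mathfrak p_\iota$, and $\int W(\mathfrak p_\iota)\,|\pi|(d\iota)\le K$. The representation must be the same for all solutions.

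For a vector or matrix $U$ with $dJ$ rows, put
$$|U|_{\mathfrak p}^2=\operatorname{tr}(U^\top\tilde\Sigma_t^{-1}U)+|U^\top\tilde\Sigma_t^{-1}\beta|^2.$$

**Lemma 3.3.** *One can choose $\theta$ so that the following holds. Let $\Phi=f_t(X_t(V))$ have datum $\mathfrak p$, let $W=W(\mathfrak p)$, and let $Q$ be a cell at time $t$.*

1. *For a vector $U$, write $n(U)=|U|_{\mathfrak p}+|\eta\cdot U|$. Then $\partial_Uf_t(X_t(V))$ has cost $\lesssim n(U)W$, and $\partial_U\partial_{U'}f_t(X_t(V))$ has cost $\lesssim n(U)n(U')W$. The representations change only $\beta$ and $G$.*
2. *Each component of $\Phi\,Y_Qv$ has cost $\lesssim(1+|Y_Q\mathcal GF^\top|)W$.*
3. *For $\Gamma\in C^{\gamma'}(\mathbb R^{4d})$, the functional $\Phi\,\Gamma(v(w_0),\dots,v(w_3))$ has cost $\lesssim\|\Gamma\|_{C^{\gamma'}}W$.*

*All data in these representations have time $t$.*

*Proof.* (1) Assume $U\ne0$ and let $\rho=1/n(U)$. Cauchy's formula gives
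$$\partial_Uf_t(\mathsf x)=\frac1{2\pi\rho}\int_0^{2\pi}e^{-i\vartheta}f_t(\mathsf x+\rho e^{i\vartheta}U)\,d\vartheta.$$
The real part of the shift translates $G$ and produces a factor at most $\exp(1)$. The imaginary part replaces $\beta$ by $\beta+\rho\sin\vartheta\,U$. This raises $\beta\cdot\tilde\Sigma_t^{-1}\beta$ by at most $3$. It also at most doubles $n(U')$, so the formula can be applied a second time.

For the other two items, note that a new mark at time $t$ has $V_j=0$ and $m_j=0$ after time $t$. Adding it therefore replaces $\Sigma_t$ and $\tilde\Sigma_t$ by
$$\Sigma_t\oplus\ell_jI_d\qquad\text{and}\qquad\tilde\Sigma_t\oplus c_0\ell_jI_d.\tag{3.7}$$
We give new marks $\beta_j=0$.

(2) Let $\mathsf x=Y_Qv$ and $\rho=(1+|Y_Q\mathcal GF^\top|)^{-1}$. With $\mathsf z=\rho e^{i\vartheta}$,
$$\mathsf x_k=\frac1{2\pi\rho}\int_0^{2\pi}e^{-i\vartheta}e^{\mathsf z\mathsf x_k}d\vartheta,\qquad e^{\mathsf z\mathsf x_k}=e^{-\mathsf z^2/2}\int e^{\mathsf z\mathsf y_k}q_I(\mathsf x-\mathsf y)\,d\mathsf y.$$
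So we add the difference mark $Q$ with $\eta_{J+1}=(\operatorname{Re}\mathsf z)\,\mathsf e_k$, and absorb $e^{i(\operatorname{Im}\mathsf z)\mathsf y_k}$ into $G$.

Since $\int p_QF^\top dw'=Y_Q\mathcal GF^\top$, the integral $\int_{s<t}|F|^2$ increases by at most
$$2\rho\,|Y_Q\mathcal GF^\top|+\|p_Q\|_{L^2}^2\le C.$$
By (3.1) and (3.7), the remaining terms of $\log W$ also increase by at most $C$.

(3) Put $\Gamma_0=\Gamma$ and $\Gamma_k=\Gamma-q_{2^{-k}I}*\Gamma$ for $k\ge1$. By telescoping,
$$\Gamma=\sum_{k\ge0}q_{2^{-k}I}*\Gamma_k,\qquad\|\Gamma_k\|_\infty\lesssim2^{-k\gamma'/2}\|\Gamma\|_{C^{\gamma'}}.$$
For the $k$-th term, add the four point marks $(w_i,2^{-k})$ and replace $G$ by $G\otimes\Gamma_k/\|\Gamma_k\|_\infty$. By (3.1) and (3.7), $\log W$ increases by at most $C+C_3\theta k$, where $C_3$ does not depend on $\theta$. We choose $\theta$ with $C_3\theta\le\frac{\gamma'}4\log2$ and sum over $k$. ∎

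### 3.4 Proof of Theorem 3.1

Let $\mathbb E^1$ and $\mathbb E^2$ refer to two solutions. Define
$$\Theta=\sup\frac{|\mathbb E^1\Phi-\mathbb E^2\Phi|}{W(\mathfrak p)},$$
where the supremum runs over all observables $\Phi$ and their data $\mathfrak p$. By (3.6), $\Theta\le2$. By Fubini's theorem, the two expectations of a functional of cost $K$ differ by at most $\Theta K$.

Fix an observable $\Phi=f_t(X_t(V))$. For $s\le t$, let $\mathfrak p_s$ be its datum with $t$ replaced by $s$, and let $W_s=W(\mathfrak p_s)$.

*Step 1: growth of the weight.* Set
$$\mathcal N_s=\int|V(s,y)|_{\mathfrak p_s}^2dy+\int\Big(1+\frac1m\Big)|V[Q]|_{\mathfrak p_s}^2d\nu+\int m\,d\nu+\|F(s)\|_{L^2}^2.$$
The matrix $\tilde\Sigma_s$ is absolutely continuous in $s$, with
$$-\frac d{ds}\tilde\Sigma_s=c_0\int VV^\top dy+c_0\int\Big(1+\frac1m\Big)V[Q]V[Q]^\top d\nu.$$
Hence the derivative of the first two terms of $\log W_s$ is at least $c_0\theta$ times the first two terms of $\mathcal N_s$. The third term has derivative $\theta\int m\,d\nu$. By the choice of $C_1$, the fourth and fifth together have derivative at least $\|F(s)\|_{L^2}^2$. Therefore
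$$\frac d{ds}\log W_s\ge c_0\theta\,\mathcal N_s,\qquad\int_0^tW_s\,\mathcal N_s\,ds\le\frac{W_t}{c_0\theta}.\tag{3.8}$$

*Step 2: Itô's formula.* The time derivative of $f_s$ cancels the part of the Itô correction that comes from $e$. Writing $X_s=X_s(V)$, we obtain for each solution
$$\begin{aligned}\mathbb E\Phi=f_0(0)&+\frac12\sum_{k,l}\int_{s<t}\mathbb E\big[\mathfrak k_{kl}(w,v(w))\,\partial_{V(w)\mathsf e_k}\partial_{V(w)\mathsf e_l}f_s(X_s)\big]dw\\&+\sum_k\int_{s<t}\mathbb E\big[B_Q(v)_k\,\partial_{V[Q]\mathsf e_k}f_s(X_s)\big]d\mu.\end{aligned}\tag{3.9}$$
Indeed, the derivatives of $f_s$ are bounded by a datum-dependent multiple of $e^{\eta\cdot\mathsf x}$. Lemma 2.4 then shows that the local martingale is a martingale and that both integrals converge absolutely. The number $f_0(0)$ is the same for the two solutions.

*Step 3: the cost of the integrands.* We apply items (1), (2) and (3) of Lemma 3.3, in this order. At time $s$, the total cost of the integrands in (3.9) is at most $C\varepsilon W_s$ times
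$$\int\big(|V|_{\mathfrak p_s}^2+|F|^2\big)dy+\int\big(|V[Q]|_{\mathfrak p_s}+|F[Q]|\big)\big(1+|Y_Q\mathcal GF^\top|\big)d\nu.\tag{3.10}$$
For the linear terms we use
$$|V[Q]|_{\mathfrak p_s}\le m+\frac{|V[Q]|_{\mathfrak p_s}^2}m,\qquad|F[Q]|\lesssim m.$$
We bound the products by sums of squares. By (2.2), $\int|F[Q]|^2d\nu\lesssim\|F(s)\|_{L^2}^2$. Since $F^\top$ solves the adjoint equation on $[0,s]$, (2.2) and Proposition 2.1(iii) give
$$\int|Y_Q\mathcal GF^\top|^2d\nu\lesssim\|\mathcal GF^\top(s)\|_{H^2}^2\lesssim\int_0^s\|F\|_{H^1}^2\lesssim\|F(s)\|_{L^2}^2.$$
Thus (3.10) is at most $C\mathcal N_s$.

We now subtract the two identities (3.9) and use (3.8):
$$|\mathbb E^1\Phi-\mathbb E^2\Phi|\le C\varepsilon\,\Theta\int_0^tW_s\,\mathcal N_s\,ds\le C\varepsilon\,\Theta\,W_t.$$
So $\Theta\le C\varepsilon\Theta$, and $\Theta=0$ for small $\varepsilon$.

Finally, take $t=T$, $\beta=\eta=0$, arbitrary point marks, and $G(\mathsf y)=e^{i\mathsf k\cdot\mathsf y}$. This shows that the finite-dimensional distributions of the two solutions agree. ∎

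### 3.5 Localisation: proof of Theorem 1.2

We may take $t=T$ and $\alpha<\frac12$. Put
$$\alpha_0=\tfrac12-\tfrac\gamma8,\qquad\kappa=\tfrac12-\alpha\in(0,\tfrac\gamma8),\qquad\gamma'=\gamma\kappa.$$

*Step 1: freezing along a path.* Fix a compact set $\mathcal O_0\subset\mathcal O$. Let $\mathfrak C$ be a compact neighbourhood of $a(\mathcal O_0)$ on which all eigenvalues have positive real part. Choose $\lambda$ with $\lambda I\le\sigma\sigma^\top\le\lambda^{-1}I$ on $\mathcal O_0$. Fix $\varepsilon\le\varepsilon_0$, small in terms of $d,\mathfrak C,\lambda,\gamma'$.

Choose $\delta>0$ so that the $2\delta$-neighbourhood of $\mathcal O_0$ is relatively compact in $\mathcal O$. We also require that $a$ and $\sigma\sigma^\top$ oscillate by at most $\varepsilon/8$ on $\delta$-balls centred in $\mathcal O_0$.

Given a smooth $\mathcal O_0$-valued path $\bar u$, choose a smooth $\mathfrak C$-valued $c$ with $|c-a(\bar u)|\le\varepsilon/8$. Set $e=\sigma\sigma^\top(\bar u)$. Let $\pi_w$ be the projection onto the closed ball $\mathcal B_w$ of radius $\delta$ around $\bar u(w)$.

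Now replace $u$ by $R^{-1/2}u(R^2t,Rx)$. The equation keeps its form, on a torus of length $1/R$, with coefficients $a(R^{1/2}\,\cdot)$ and $\sigma(R^{1/2}\,\cdot)$. We rescale all other objects accordingly and keep their names. For small $R$, the map $c$ is slow and the Hölder seminorms of the coefficients are small. In particular,
$$\|a\circ\pi_w-c(w)\|_{C^{\gamma'}}\le\varepsilon,\qquad\|\sigma\sigma^\top\circ\pi_w-e(w)\|_{C^{\gamma'}}\le\varepsilon.\tag{3.11}$$
The equation reads
$$\mathcal Lu=\partial_x^2(A(u)-cu)+Mu+b(u)+\sigma(u)\xi.\tag{3.12}$$

Every continuous $\mathcal O$-valued path lies within $\delta$ of $\bar u$ for one of countably many choices of $(\mathcal O_0,\bar u)$. Below, constants $C'$ may depend on all these choices.

*Step 2: regularity.* We claim that almost surely $\|u\|_\alpha<\infty$ on $[0,T']$ for every $T'<\zeta$ with $T'\le T$. By countability, we may fix $T'$ and $\bar u$. We then work on the event that $\zeta>T'$ and $u(w)\in\mathcal B_w$ up to time $T'$.

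The function $\tilde A(w,\mathsf y)=A(\pi_w\mathsf y)-c(w)\pi_w\mathsf y$ is bounded, Lipschitz in $w$, and $\varepsilon$-Lipschitz in $\mathsf y$. By (3.12), $u$ is a fixed point of
$$f\mapsto P_{\cdot,0}u_0+\mathcal G\big(Mu+b(u)+\sigma(u)\xi\big)+\mathcal G\partial_x^2\tilde A(\cdot,f).$$
The first two terms do not depend on $f$ and have finite $\|\cdot\|_\alpha$ norm. By Proposition 2.1(iii), the map is a contraction of $L^2$. By Proposition 2.1(ii), it preserves a sufficiently large ball for $\|\cdot\|_\alpha$. This ball is closed in $L^2$, so it contains $u$.

*Step 3: tubes.* Let $\mathcal X$ be the closure of the smooth functions in $\|\cdot\|_{\alpha_0}$, and consider the open set
$$\mathcal U=\{f\in\mathcal X:\ f(w)\in\operatorname{int}\mathcal B_w\text{ for all }w,\ \ [f]_{\alpha_0}<N\}.$$
By Step 2, countably many such tubes cover almost all paths with $\zeta>T$. It suffices to show that the law of $u$ on $\{\zeta>T,\ u\in\mathcal U\}$ does not depend on the solution. We may assume that $\mathcal U$ contains a path starting from $u_0$.

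Let $\tau$ be the first time $t\le T$ at which $u|_{[0,t]}$ violates one of the two constraints, with $\tau=\infty$ if there is none. By Step 2, the seminorm on $[0,t]$ is continuous in $t$. By the Arzelà–Ascoli theorem and Definition 1.1, $\tau\wedge T<\zeta$. Thus $\{\tau=\infty\}=\{\zeta>T,\ u\in\mathcal U\}$.

*Step 4: reduction to the model equation.* We first remove the initial condition. Put $\mathfrak g^0(w)=a(\pi_wu_0(y))-c(w)$ and consider the linear deterministic equation
$$u^\circ=P_{\cdot,0}u_0+\int\phi_Q\,\mathfrak g^0(w)\,Y_Qu^\circ\,d\mu.$$
Proposition 2.1(ii) gives $|Y_QP_{\cdot,0}u_0|\le C'\omega_\kappa(Q)$, by the Hölder bound if $s\le r^2$ and by the gradient bound otherwise. Lemma 2.2(b,c,d) and a Neumann series then give a solution with
$$|Y_Qu^\circ|\le C'\omega_\kappa(Q),\qquad\|u^\circ\|_\alpha<\infty.$$

Let $v=u-u^\circ$. Up to time $\tau$,
$$Y_Q(A(u)-cu)-\mathfrak g^0Y_Qu^\circ=\big(a(u(w))-c(w)\big)Y_Qv+\mathcal R_Q\big(u(w_0),\dots,u(w_3)\big),$$
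where
$$\begin{aligned}\mathcal R_Q(\mathsf y)={}&r^{-1/2}\sum_i(-1)^{3-i}\binom3i\Big[A(\mathsf y_i)-A(\mathsf y_0)-a(\mathsf y_0)(\mathsf y_i-\mathsf y_0)-\big(c(w_i)-c(w)\big)\mathsf y_i\Big]\\&+\big(a(\mathsf y_0)-a(\pi_wu_0(y))\big)Y_Qu^\circ.\end{aligned}$$
The argument of $\mathcal R_Q$ lies in the nonempty closed convex set
$$\mathcal D_Q=\big\{\mathsf y:\ \mathsf y_0\in\mathcal B_w,\ \ |\mathsf y_0-u_0(y)|\le Ns^{\alpha_0/2},\ \ |\mathsf y_i-\mathsf y_0|\le N(3r)^{\alpha_0}\big\}.$$

For small $r$, we have on $\mathcal D_Q$
$$|\mathcal R_Q|\le C'\big(r^{\alpha_0(1+\gamma)-1/2}+r^{1/2}+s^{\gamma\alpha_0/2}\omega_\kappa\big)\le C'r^\kappa.$$
Here we used $\alpha_0(1+\gamma)-\frac12\ge\frac\gamma4>\kappa$ and $\frac{\gamma\alpha_0}2>\kappa$. The $\gamma$-Hölder seminorm of $\mathcal R_Q$ on $\mathcal D_Q$ is at most $C'r^{-1/2}$. Interpolation gives
$$\|\mathcal R_Q\|_{C^{\gamma'}(\mathcal D_Q)}\le C'r^{\kappa(1-\kappa)-\kappa/2}=C'r^{\kappa\alpha}.$$
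This is at most $\varepsilon$ for $r\le r_1$, with some $r_1>0$.

Let $\Pi_Q$ be the nearest-point projection onto $\mathcal D_Q$. Define
$$\varsigma(w,\mathsf y)=\sigma\big(\pi_w(u^\circ(w)+\mathsf y)\big),\qquad\mathfrak g(w,\mathsf y)=a\big(\pi_w(u^\circ(w)+\mathsf y)\big)-c(w),$$
$$\mathfrak h_Q(\mathsf y)=\mathbf 1_{r\le r_1}\,\mathcal R_Q\big(\Pi_Q\big((u^\circ(w_i)+\mathsf y_i)_i\big)\big).$$
By (3.11) and the last bound, these coefficients satisfy Assumption 2.3.

By (2.1) and (3.12), $v$ solves (2.4) up to time $\tau$, with the additional forcing
$$\mathfrak b=\mathcal S(A(u)-cu)+Mu+b(u)+\int_{r>r_1}\psi_Q\,\mathcal R_Q\,d\nu.$$
Up to $\tau$, this forcing is bounded by a deterministic constant. Girsanov's theorem gives an equivalent measure $\mathbb Q$ under which
$$\tilde\xi=\xi+\mathbf 1_{s\le\tau}\,\sigma(u)^{-1}\mathfrak b$$
is a white noise. Under $\mathbb Q$, the field $v$ solves (2.4) with noise $\tilde\xi$ up to time $\tau$.

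*Step 5: continuation after $\tau$.* Define $v^n$ by the right-hand side of (2.4) with noise $\tilde\xi$. For $s\le\tau$, evaluate the coefficients at $v(s,\cdot)$. For $s>\tau$, evaluate them at $v^n(\lfloor ns\rfloor/n,\cdot)$.

This definition is recursive over the time steps. It gives $v^n=v$ up to $\tau$, and $\|v^n\|_\alpha<\infty$ by induction. If $I^n$ denotes the stochastic convolution, Lemma 2.2(d) gives
$$\|v^n\|_\alpha\le\|I^n\|_\alpha+C\varepsilon(\|v^n\|_\alpha+1).$$
All moments of $\|v^n\|_\alpha$ are therefore bounded uniformly in $n$, and the laws are tight in $\mathcal X$.

Every limit law solves the martingale problem associated with (2.4). Indeed, the delay is negligible by equicontinuity, and the coefficients are continuous in the solution. For a smooth test function $f$ one has $|f[Q]|\le C'r^{7/2}$, so the drift passes to the limit by dominated convergence. Since $\varsigma$ is invertible, the limit is the law of a solution of (2.4).

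By Theorem 3.1, this law does not depend on the solution $u$ we started from. On the other hand,
$$\{u^\circ+v^n\in\mathcal U\}=\{\tau=\infty\},$$
and $u^\circ+v^n=u$ on this event. We test against bounded continuous functions supported in the open set $\mathcal U$. This shows that the $\mathbb Q$-law of $u$ on $\{\tau=\infty\}$ is the same for all solutions.

*Step 6: return to the original measure.* On $\{\tau=\infty\}$,
$$\frac{d\mathbb P}{d\mathbb Q}=\exp\Big(\int(\sigma\sigma^\top)^{-1}\mathfrak b\cdot\sigma\,\tilde\xi(dw)-\frac12\int|\sigma^{-1}\mathfrak b|^2dw\Big).$$
The equation expresses the values of $\sigma(u)\tilde\xi$ on smooth test functions as explicit functionals of $u$. Approximate the integrand by mollifying it in space and averaging it over the preceding interval of a time grid. The resulting elementary integrals converge in probability, and they are the same Borel functionals of $u$ for every solution.

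Hence the joint $\mathbb Q$-law of $u$ and $d\mathbb P/d\mathbb Q$ on $\{\tau=\infty\}$ does not depend on the solution. The same is then true of the $\mathbb P$-law of $u$ on this event. ∎

## 4 Global-in-time solutions

We use two results for scalar equations on $[0,1]\times\mathbb T$.

**(A)** Let $a$ be Lipschitz, bounded, and bounded away from zero. Let $g$ be Lipschitz and bounded, and let $v_0\in C^\alpha$. Then
$$\partial_tv=\partial_x(a(v)\partial_xv)+g(v)\xi\tag{4.1}$$
has a unique Itô solution [BGN24, Sec. 4.2]. It satisfies $\mathbb E\|v\|_{\alpha_1}^2\le C'$, where $\alpha_1>0$ and $C'$ depend only on $\alpha$, the upper and lower bounds on $a$, $\|g\|_\infty$ and $\|v_0\|_{C^\alpha}$. This is obtained in [BGN24, Sec. 4.3], where [OW19b, Lem. 1] bounds the Hölder norm of $v$ by that of the solution of the heat equation with the same forcing.

**(B)** Let $a,g,H$ be smooth and constant near $\pm\infty$, with $a\ge\lambda$ and $H(0)=0$. Put $\Psi(x)=\int_0^xe^H$. Choose the renormalisation of (1.2) to satisfy the chain rule and the Itô assumption of [BGN24]. Then the solution $u$ exists on $[0,1]$, and $\Psi(u)$ is the Itô solution of (4.1) with coefficients
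$$\hat a=a\circ\Psi^{-1},\qquad\hat g=(ge^H)\circ\Psi^{-1}.\tag{4.2}$$
See [BGN24, Sec. 4 and Sec. 4.1].

**Proposition 4.1.** *Let $(a,g)$ and $(a_n,g_n)$ be as in Theorem 1.3, and let $\alpha>\frac12-\frac\gamma8$. Let $v_0^n$ be bounded in $C^\alpha$ and converge uniformly to $v_0$. Then the corresponding solutions $v_n$ of (4.1) converge in law in $C([0,1]\times\mathbb T)$. The limit is the unique law of a solution of (1.1) with $A'=a$, $b=0$, $\sigma=g$ and initial condition $v_0$.*

*Proof.* The laws are tight by (A). Let $A_n=\int_0^\cdot a_n$. For smooth $f$, the process
$$\langle v_n(t)-v_0^n,f\rangle-\int_0^t\langle A_n(v_n),f''\rangle\,ds$$
is a martingale with bracket $\int_0^t\|g_n(v_n)f\|_{L^2}^2ds$. These brackets are uniformly bounded, and $(A_n,g_n)\to(A,g)$ locally uniformly.

Every limit law therefore solves the martingale problem for $(A,g)$. Since $g$ does not vanish, it is the law of a solution of (1.1) with $\zeta=\infty$. By Theorem 1.2, this is the law of every solution, so the whole sequence converges. ∎

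*Proof of Theorem 1.3.* Approximations $(a_n,g_n)$ exist by truncation and mollification. The first claim is then Proposition 4.1.

For the second claim, let $\Psi_n=\int_0^\cdot e^{H_n}$ and $\Psi=\int_0^\cdot e^H$. These maps are uniformly bi-Lipschitz, and $\Psi_n^{\pm1}\to\Psi^{\pm1}$ locally uniformly. Hence the coefficients $(\hat a_n,\hat g_n)$ given by (4.2) converge locally uniformly to $(\hat a,\hat g)$. The limits are bounded and locally $\gamma$-Hölder, with $\hat a\ge\lambda$ and $\hat g$ nowhere zero. The initial conditions $\Psi_n(u_0)$ are bounded in $C^\alpha$, for $\alpha\le1$, and converge uniformly to $\Psi(u_0)$.

By (B) and Proposition 4.1, $\Psi_n(u_n)$ converges in law to the solution $v$ of (4.1) with coefficients $(\hat a,\hat g)$ and initial condition $\Psi(u_0)$. Thus $u_n$ converges in law to $\Psi^{-1}(v)$. ∎
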